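\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\real}{\mathbb R}
\newcommand{\hyp}{\mathbb H^n}
\newcommand{\sph}{\mathbb S}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Teich}{\operatorname{Teich}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Orth}{\operatorname{O}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tf}{\tilde f}

\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{mainthm}[equation]{Main Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{eg}[equation]{Example}

\newcounter{step}
\newenvironment{step}{\refstepcounter{step}\par\medskip\noindent\em Step \thestep.\ }{\upshape}

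\begin{document}

\title{Mostow rigidity for laminations without invariant measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact lamination whose leaves are hyperbolic manifolds of dimension $n\ge3$. No transverse measure is assumed to exist. We show that the marked hyperbolic structure of $M$ is determined by its restrictions to the minimal sets. For minimal $M$, every leafwise homotopy equivalence to another such lamination is homotopic to a linear stretch along horospheres, followed by an isometry. This identifies the Teichm\"uller space of $M$, which has dimension at most $n(n-1)/2-1$, and gives a necessary and sufficient condition for Mostow rigidity. Rigidity can fail for solenoidal manifolds: over every closed hyperbolic $n$-manifold there is a minimal Cantor bundle with uncountably many non-isometric hyperbolic structures.

The structure theorem extends to leaves that are modelled on other symmetric spaces of noncompact type.
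\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge3$. By a \emph{hyperbolic lamination} we mean a compact, metrizable foliated space $M$ with $n$-dimensional leaves, together with a Riemannian metric of curvature $-1$ on the leaves. The changes of charts and the metric are smooth along the leaves, and all their leafwise derivatives are continuous. A continuous map $M\to M'$ is \emph{leafwise} if it sends each leaf into a leaf. A homotopy is \emph{leafwise} if it sends $L\times[0,1]$ into a single leaf, for each leaf $L$. If the transversals are totally disconnected, then $M$ is a solenoidal manifold \cite{Sullivan}. In that case the leaves are the path components, so all maps and homotopies into $M$ are leafwise.

When $M$ and $M'$ each consist of one leaf, Mostow's theorem \cite{Mostow68} says that every homotopy equivalence $M\to M'$ is homotopic to an isometry. For which laminations does this remain true? We answer this question completely for minimal laminations, and show that an arbitrary lamination is rigid whenever its minimal sets are. (A \emph{minimal set} is a nonempty, closed union of leaves in which every leaf is dense.) Up to homotopy, only the following two kinds of maps occur in the minimal case.

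\begin{eg}\label{basic}
We write $\hyp=\{(x,y)\mid x\in\real^{n-1},\ y>0\}$, with the metric $(|dx|^2+dy^2)/y^2$.
\begin{enumerate}
\item[A.] An \emph{isometry} is a homeomorphism $M\to M'$ that maps each leaf isometrically onto a leaf.

\item[B.] An \emph{end field} on $M$ is a continuous vector field $V$, tangent to the leaves, whose lift to the universal cover of each leaf is $y\,\partial/\partial y$ in suitable half-space coordinates. Suppose there is one. A continuous endomorphism or subbundle of the bundle $V^\perp$ is \emph{parallel} if, in these coordinates, it is constant with respect to the basis $\partial/\partial x_1,\dots,\partial/\partial x_{n-1}$.

Let $S$ be a parallel endomorphism that is symmetric and positive definite, with $\det S=1$. The formula
$$\frac{\langle S\,dx,dx\rangle+dy^2}{y^2}$$
defines another hyperbolic structure on the same foliated space. We denote it by $M_S$, and call the identity map $M\to M_S$ a \emph{stretch}. The identity $M\to M$ counts as the \emph{trivial} stretch, whether or not $M$ has an end field.
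\end{enumerate}
\end{eg}

\begin{mainthm}\label{main}
Let $f\colon M\to M'$ be a leafwise homotopy equivalence between hyperbolic laminations.
\begin{enumerate}
\item\label{main-min} If $M$ is minimal, then there exist a unique stretch $c\colon M\to M_S$ and a unique isometry $b\colon M_S\to M'$, such that $f$ is leafwise homotopic to $b\circ c$. In particular, $f$ is leafwise homotopic to a homeomorphism.
\item\label{main-gen} In general, $f$ restricts to a leafwise homotopy equivalence from each minimal set of $M$ to a minimal set of $M'$. If the stretches of all these restrictions are trivial, then $f$ is leafwise homotopic to a unique isometry.
\end{enumerate}
\end{mainthm}

\begin{defn}
The \emph{Teichm\"uller space} $\Teich(M)$ consists of the leafwise homotopy equivalences from $M$ to hyperbolic laminations. Two of them, $f_1$ and $f_2$, are identified if $f_2$ is leafwise homotopic to $b\circ f_1$ for some isometry $b$. We say that $M$ is \emph{rigid} if $\Teich(M)$ is a point.
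\end{defn}

\begin{cor}\label{teich}
Let $M$ be minimal. If $M$ has no end field, then it is rigid. Otherwise the end field $V$ is unique, and the stretches parametrize $\Teich(M)$ bijectively. Evaluating $S$ at one point then identifies $\Teich(M)$ with a totally geodesic submanifold of $\SL_{n-1}(\real)/\SO(n-1)$.

Consequently, $M$ fails to be rigid if and only if it has an end field $V$ such that $V^\perp$ has a parallel subbundle other than $0$ and $V^\perp$.
\end{cor}

\begin{cor}\label{restrict}
For every hyperbolic lamination $M$, the restriction map $\Teich(M)\to\prod_K\Teich(K)$ is injective, where $K$ ranges over the minimal sets. In particular, $M$ is rigid if each minimal set has at least one of the following:
\begin{itemize}
\item a nonzero transverse invariant measure;
\item a leaf whose fundamental group is not virtually abelian;
\item for $n=3$, a closed geodesic whose holonomy is a rotation through an angle that is not a multiple of $\pi$.
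\end{itemize}
\end{cor}

For foliated bundles, the criterion depends only on the action on the fibre. Let $\sph=\real^{n-1}\cup\{\infty\}$ be the boundary of $\hyp$, and let $\Gr_k(T\sph)$ be the space of its tangent $k$-planes.

\begin{thm}\label{bundles}
Let $N=\Gamma\backslash\hyp$ be a closed hyperbolic manifold. For a minimal action of $\Gamma$ on a compact metrizable space $Y$, put $M_Y=\Gamma\backslash(\hyp\times Y)$.
\begin{enumerate}
\item\label{bundles-crit} $M_Y$ is rigid if and only if there is no continuous, $\Gamma$-equivariant map $Y\to\Gr_k(T\sph)$ with $0<k<n-1$.
\item\label{bundles-eg} There is a minimal action of $\Gamma$ on a Cantor set $Y$, such that $\Teich(M_Y)$ is all of $\SL_{n-1}(\real)/\SO(n-1)$. This solenoidal manifold carries uncountably many hyperbolic structures, no two of which are isometric, even if the markings are disregarded.
\end{enumerate}
\end{thm}

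Mostow rigidity for foliations was proved by R.~J.~Zimmer \cite{Zimmer} in higher rank, and by P.~Pansu and R.~J.~Zimmer \cite{PZ} in rank one. These theorems are measure-theoretic, and assume a transverse invariant measure. F.~Alcalde Cuesta, M.~Mart\'{\i}nez and A.~Verjovsky \cite{AMV} recently proved Mostow rigidity for a class of foliated bundles, the skew solenoidal manifolds. Theorem~\ref{main} needs neither a measure nor a bundle structure, and Theorem~\ref{bundles} determines exactly which minimal foliated bundles are rigid.

The analytic tool is the classical one of magnifying a quasiconformal map at a point of differentiability; see P.~Tukia \cite{Tukia} and the exposition in \cite{DK}. We apply it to the family of boundary maps of all the leaves at once. Leaves with a distinguished point at infinity appear in the work of M.~Lyubich and Y.~Minsky \cite{LM} on rational maps, and our parallel subbundles play the role that invariant line fields play there.

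If $M$ is not minimal, we do not determine which deformations of the minimal sets extend to $M$. Thus, in that case, rigidity of the minimal sets is only shown to be a sufficient condition. The last section treats leaves that are modelled on other symmetric spaces, including those with hyperbolic-plane factors.

\section{Preliminaries}

Let $G=\Isom(\hyp)$, which we also regard as the M\"obius group of $\sph$, and let $o=(0,1)\in\hyp$. A subset of a lamination is \emph{saturated} if it is a union of leaves.

\subsection{Lifts of leafwise maps}

Let $F(M)$ be the compact space of orthonormal frames tangent to the leaves of $M$. The leaves are complete. So, for each $z\in F(M)$, there is a unique Riemannian covering $e_z$ from $\hyp$ onto a leaf that sends the standard frame at $o$ to $z$. The map $(z,p)\mapsto e_z(p)$ is continuous, as are its derivatives in $p$, because geodesics depend continuously on parameters. The group $G$ acts on $F(M)$ by the rule $e_{zg}=e_z\circ g$.

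A leaf meets a flow box in countably many plaques, so a connected subset of this intersection lies in one plaque. Hence leafwise maps and homotopies are continuous for the manifold topologies of the leaves, and can be lifted.

\begin{defn}
Let $f\colon M\to M'$ be leafwise. A \emph{lift of $f$ at $z\in F(M)$} is a continuous map $\tf\colon\hyp\to\hyp$, such that $e_{z'}\circ\tf=f\circ e_z$ for some $z'\in F(M')$. The lifts at $z$ are precisely the maps $g\tf$ with $g\in G$. Also, $\tf g$ is a lift at $zg$.
\end{defn}

\begin{lem}\label{equicont}
The lifts of a leafwise map, at all frames, are uniformly equicontinuous. If $f_0$ and $f_1$ are leafwise homotopic, then there is a constant $C$, such that each lift of $f_0$ is within distance $C$ of a lift of $f_1$ with the same frames $z$ and $z'$.
\end{lem}

\begin{proof}
Let $h\colon M\times[0,1]\to M'$ be a leafwise homotopy, possibly constant, and let $\epsilon>0$. Cover $M'$ by finitely many flow boxes whose plaques are simply connected and have intrinsic diameter less than $\epsilon$. By compactness, there is some $\delta>0$ with the following property: for each $z\in F(M)$ and each interval $J$ of length at most $\delta$, the set $h\bigl(e_z(B(o,\delta))\times J\bigr)$ lies in one of the boxes. This set is connected and lies in a leaf, so it lies in a plaque. Therefore any lift of $h\circ(e_z\times\mathrm{id})$ sends $B(o,\delta)\times J$ to a set of diameter at most $\epsilon$. Replacing $z$ by $zg$ moves $o$ to an arbitrary point. Both assertions follow.
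\end{proof}

\begin{lem}\label{qi}
Let $f\colon M\to M'$ have a leafwise homotopy inverse $f'$.
\begin{enumerate}
\item\label{qi-unif} The lifts of $f$ are quasi-isometries, with uniform constants.
\item\label{qi-inv} If $e_{z'}\tf=fe_z$, then $f'$ has a lift $\tf'$ with $e_z\tf'=f'e_{z'}$, such that $\tf'\tf$ is at bounded distance from the identity.
\item\label{qi-cont} Suppose $z_k\to z$. After passing to a subsequence, there are lifts $\tf_k$ at $z_k$ that converge locally uniformly to a lift $\tf$ at $z$. The frames $z'_k$ belonging to $\tf_k$ can be chosen to converge to a frame $z'$ belonging to $\tf$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{equicont}, the map $f'fe_z$ has a lift through $e_z$ that is within a uniform distance $C$ of the identity. The map $f'e_{z'}$ also lifts through $e_z$. After composing with a deck transformation, we may assume that its lift $\tf'$ makes $\tf'\tf$ equal to the lift of $f'fe_z$ just found. This proves~(\ref{qi-inv}).

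Uniformly equicontinuous maps of a geodesic space are uniformly coarsely Lipschitz, so it follows that $\tf$ is a quasi-isometric embedding. Interchanging $f$ and $f'$, we find a deck transformation $\gamma$ of $e_{z'}$, such that $\gamma\tf\tf'$ is within a uniform distance of the identity. Thus the image of $\tf$ is uniformly coarsely dense, which proves~(\ref{qi-unif}).

For (\ref{qi-cont}), choose the lifts so that $\tf_k(o)=o$. Compactness of $F(M')$ and the Arzel\`a--Ascoli theorem give a subsequence along which $z_k'$ and $\tf_k$ converge. The equation $e_{z_k'}\tf_k=fe_{z_k}$ passes to the limit.
\end{proof}

\subsection{Affine maps}

\begin{defn}\label{affine-defn}
Let $\phi$ be a homeomorphism of $\sph$. A point $\xi$ is a \emph{pole} of $\phi$ if $\phi=g\alpha g'$, where $g,g'\in G$, $g'(\xi)=\infty$, and $\alpha(x)=Ax+v$ is an affine bijection of $\real^{n-1}$. We call $\phi$ \emph{affine} if it has a pole. In this case, put
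$$\kappa(\phi)=\|A\|\,\|A^{-1}\|,\qquad \hat\phi=g\hat\alpha g',\qquad\text{where }\ \hat\alpha(x,y)=\bigl(Ax+v,\ |\det A|^{1/(n-1)}y\bigr).$$
The map $\hat\phi$ is a bi-Lipschitz diffeomorphism of $\hyp$ with boundary map $\phi$. A leafwise map of laminations is \emph{affine} if all of its lifts have the form $\hat\phi$.
\end{defn}

\begin{lem}\label{affine}
Let $\phi$ be a homeomorphism of $\sph$.
\begin{enumerate}
\item\label{affine-pole} If $\phi$ has two poles, then $\phi\in G$.
\item\label{affine-nat} If $\phi$ is affine, then $\kappa(\phi)$ and $\hat\phi$ are well defined, and $\kappa(\phi)=1$ exactly when $\phi\in G$. For $g,g'\in G$, the extensions of $g\phi g'$ and $\phi^{-1}$ are $g\hat\phi g'$ and $\hat\phi^{-1}$, and $\kappa(g\phi g')=\kappa(\phi)$.
\item\label{affine-closed} If $\phi$ is a uniform limit of affine homeomorphisms $\phi_k$, then $\phi$ is affine, $\kappa(\phi_k)\to\kappa(\phi)$, and $\hat\phi_k\to\hat\phi$ in $C^\infty_{\mathrm{loc}}$. Every accumulation point of a sequence of poles of the $\phi_k$ is a pole of $\phi$.
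\end{enumerate}
\end{lem}

\begin{proof}
(\ref{affine-pole}) Let $N_\xi\subset G$ be the group of translations, in a chart that sends $\xi$ to $\infty$. If $\xi$ is a pole, then $\phi N_\xi\phi^{-1}=N_{\phi(\xi)}$. Any two of these groups generate the identity component $G^\circ$. So a map $\phi$ with two poles normalizes $G^\circ$. Every continuous automorphism of $G^\circ$ is conjugation by an isometry, so $g^{-1}\phi$ centralizes $G^\circ$ for some $g\in G$. Each $\xi$ is the only fixed point of $N_\xi$, and is therefore fixed by $g^{-1}\phi$. Thus $\phi=g$.

(\ref{affine-nat}) The assignment $\alpha\mapsto\hat\alpha$ is a homomorphism, and it sends each similarity to the isometry with that boundary map. The elements of $G$ that fix $\infty$ are exactly the similarities. This settles the case $\phi\in G$. If $\phi\notin G$, then the pole is unique, so $\alpha$ is determined up to composition with similarities on either side. All of the assertions follow.

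(\ref{affine-closed}) The stabilizer of $o$ is compact and transitive on $\sph$. So, given a pole $\xi_k$ of $\phi_k$, we may write $\phi_k=g_k\alpha_kg_k'$ with $g_k,g_k'$ in this stabilizer and $g_k'(\xi_k)=\infty$. Every subsequence has a further subsequence along which $g_k$ and $g_k'$ converge. Then $\alpha_k$ converges uniformly to a homeomorphism of $\sph$ that fixes $\infty$. This limit is an affine bijection of $\real^{n-1}$, and the coefficients of $\alpha_k$ converge to its coefficients. The conclusions hold along the subsequence, and hence, by~(\ref{affine-nat}), along the whole sequence.
\end{proof}

\begin{cor}\label{unique}
Two affine maps $M\to M'$ that are leafwise homotopic are equal.
\end{cor}

\begin{proof}
By Lemma~\ref{equicont}, they have lifts with the same frames that are a bounded distance apart. These lifts have the same boundary map $\phi$, so both are $\hat\phi$.
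\end{proof}

\begin{lem}\label{one-end}
A minimal hyperbolic lamination has at most one end field.
\end{lem}

\begin{proof}
The set on which two end fields agree is closed and saturated. If it were empty, the angle between the fields would have a positive lower bound. But the visual angle between two given points of $\sph$ tends to $0$ as the observer moves away from the geodesic that joins them.
\end{proof}

\subsection{Classical facts}

We use the following results of Mostow \cite{Mostow68} and Gehring \cite{Gehring}; see also \cite{DK}. The second sentence of (\ref{classical-bdy}) is a standard consequence of the Morse Lemma.

\begin{thm}\label{classical}\mbox{}
\begin{enumerate}
\item\label{classical-bdy} A quasi-isometry of $\hyp$ induces a quasiconformal homeomorphism of $\sph$. If quasi-isometries with uniform constants converge locally uniformly, then their boundary maps converge uniformly to the boundary map of the limit.
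\item\label{classical-diff} A quasiconformal homeomorphism of $\sph$ has an invertible derivative almost everywhere.
\item\label{classical-conf} If this derivative is a similarity almost everywhere, then the homeomorphism belongs to $G$.
\end{enumerate}
\end{thm}

We also recall that $G$ acts properly on the space of triples of distinct points of $\sph$.

\section{Proof of the Main Theorem}

We show that almost every geodesic ray, in every leaf, accumulates only on leaves whose boundary maps are affine. Moreover, these affine maps record the derivative of the original boundary map at the end of the ray. The first fact gives part~(\ref{main-min}) of the theorem, and the second gives part~(\ref{main-gen}).

\begin{proof}[Proof of Theorem~\ref{main}]
For $z\in F(M)$, let $\phi_z$ be the boundary map of a lift of $f$ at $z$. It exists by Lemma~\ref{qi}, and is determined up to composition on the left with an element of $G$. We have
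\begin{equation}\label{equivariance}
G\phi_{zg}=G\phi_z\,g\qquad\text{for all }g\in G.
\end{equation}
Let $Z$ be the set of points $e_z(o)$ for which $\phi_z$ is affine, and define $\kappa\colon Z\to[1,\infty)$ by $\kappa\bigl(e_z(o)\bigr)=\kappa(\phi_z)$.

\begin{step}\label{closed}
The set $Z$ is closed and saturated. The function $\kappa$ is continuous, and is constant on each leaf.
\end{step}
The frames over a given leaf form one $G$-orbit. So (\ref{equivariance}) shows that $Z$ is saturated, and that $\kappa$ is well defined and constant on leaves. Suppose $x_k\to x$, with $x_k\in Z$. Along a subsequence, there are frames $z_k\to z$ over these points. By Lemma~\ref{qi}(\ref{qi-cont}) and Theorem~\ref{classical}(\ref{classical-bdy}), we may assume $\phi_{z_k}\to\phi_z$ uniformly. Now apply Lemma~\ref{affine}(\ref{affine-closed}).

\begin{step}\label{zoom}
Suppose $\phi_z$ has an invertible derivative $A$ at $\xi\in\sph$, and let $r$ be the geodesic ray from $o$ to $\xi$. Then every accumulation point $x$ of $e_z(r(t))$, as $t\to\infty$, belongs to $Z$, and $\kappa(x)=\|A\|\,\|A^{-1}\|$.
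\end{step}
By rotating the frame and changing the lift, we may assume $\xi=0=\phi_z(0)$. Let $a_t\in G$ be multiplication by $e^{-t}$, so $r(t)=a_t(o)$. By the definition of the derivative,
$$\psi_t=a_t^{-1}\phi_za_t\longrightarrow A\quad\text{locally uniformly on }\real^{n-1}.$$
Choose $t_k\to\infty$, such that $za_{t_k}$ converges to a frame $w$ over $x$. By (\ref{equivariance}), Lemma~\ref{qi}(\ref{qi-cont}) and Theorem~\ref{classical}(\ref{classical-bdy}), we may assume there are $g_k\in G$, such that $g_k\psi_{t_k}\to\phi_w$ uniformly.

Fix a triple $\tau$ of distinct points of $\real^{n-1}$. Both $\psi_{t_k}(\tau)$ and $g_k\psi_{t_k}(\tau)$ converge to triples of distinct points. By properness, a subsequence of $g_k$ converges to some $g\in G$. Therefore $\phi_w=gA$.

\begin{step}\label{minimal}
Every minimal set $K$ is contained in $Z$, and $\kappa$ is constant on $K$.
\end{step}
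Apply Step~\ref{zoom} to a frame over $K$ and to a point $\xi$ given by Theorem~\ref{classical}(\ref{classical-diff}). Since $K$ is compact and saturated, the ray accumulates in $K$. Hence $K$ meets $Z$, and Step~\ref{closed} gives both conclusions.

\begin{step}\label{straighten}
The restriction $f|_Z$ is leafwise homotopic to an affine map $f^\flat\colon Z\to M'$.
\end{step}
Let $z$ be a frame over $Z$, let $e_{z'}\tf=fe_z$, and let $\phi$ be the boundary map of $\tf$. For $p\in\hyp$, let $s\mapsto\tilde h(p,s)$ be the constant-speed geodesic from $\tf(p)$ to $\hat\phi(p)$, parametrized by $[0,1]$. Define
$$h\bigl(e_z(p),s\bigr)=e_{z'}\bigl(\tilde h(p,s)\bigr).$$
Any other description of the same point of $Z$ replaces $(z,p,z',\tf)$ by $(zg,\,g^{-1}p,\,z'g',\,g'^{-1}\tf g)$, for some $g,g'\in G$. So $h$ is well defined, by Lemma~\ref{affine}(\ref{affine-nat}).

To check continuity, take $p=o$ and choose convergent frames and lifts, as in Step~\ref{closed}. The extensions $\hat\phi$ then converge too, by Lemma~\ref{affine}(\ref{affine-closed}). Thus $h$ is a leafwise homotopy from $f|_Z$ to the affine map $f^\flat=h(\cdot,1)$. The same argument shows that the leafwise derivatives of $f^\flat$ are continuous.

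\begin{step}\label{homeo}
Let $W\subset Z$ be closed and saturated. Then $f^\flat$ maps $W$ homeomorphically onto a closed, saturated set $W'$, and $f$ restricts to a leafwise homotopy equivalence $W\to W'$.
\end{step}
Since $\hat\phi$ is surjective, $f^\flat$ maps leaves onto leaves. So $W'=f^\flat(W)$ is compact and saturated. A leafwise homotopy inverse $f'$ of $f$ maps $W'$ into $W$. Leafwise homotopies to the identity preserve saturated sets, so the last assertion follows.

With the notation of Step~\ref{straighten}, Lemma~\ref{qi}(\ref{qi-inv}) gives a lift of $f'$, with frames $z'$ and $z$, whose boundary map is $\phi^{-1}$. Hence $(f')^\flat$ is defined on $W'$, and
$$f^\flat e_z=e_{z'}\hat\phi,\qquad (f')^\flat e_{z'}=e_z\hat\phi^{-1}.$$
So $f^\flat|_W$ and $(f')^\flat|_{W'}$ are inverse to each other.

\begin{step}\label{poles}
On the set $U=\{x\in Z\mid\kappa(x)>1\}$, there are an end field $V$ and a parallel endomorphism $S$, as in Example~\ref{basic}B, such that $f^\flat$ pulls back the metric of $M'$ to the metric defined by $S$.
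\end{step}
For $z$ over $U$, the map $\phi_z$ has exactly one pole. Let $V$ be the field whose lift by $e_z$ consists of the unit vectors that point toward this pole. It is well defined by (\ref{equivariance}), and continuous by Lemma~\ref{affine}(\ref{affine-closed}). Choose half-space coordinates in which the pole and its image are at $\infty$. Then $f^\flat$ lifts to a map $\hat\alpha$ as in Definition~\ref{affine-defn}. This pulls back the hyperbolic metric to
$$\frac{\langle S\,dx,dx\rangle+dy^2}{y^2},\qquad\text{where }S=|\det A|^{-2/(n-1)}A^{\mathsf T}A.$$
The matrix $S$ is constant and has determinant $1$. The field $S$ is continuous on $U$, because the derivative of $f^\flat$ is continuous.

\begin{step}
Part~\textup{(\ref{main-min})} holds.
\end{step}
By Step~\ref{minimal}, we have $Z=M$, and $\kappa$ is constant. By Step~\ref{homeo}, $f^\flat$ is a homeomorphism onto $M'$; it is onto because the image of a leafwise homotopy equivalence meets every leaf. If $\kappa=1$, then $f^\flat$ is an isometry. If $\kappa>1$, then Step~\ref{poles} says that $f^\flat\colon M_S\to M'$ is an isometry.

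For uniqueness, note that any composition $b\circ c$ of a stretch and an isometry is affine. If it is leafwise homotopic to $f$, then it equals $f^\flat$, by Corollary~\ref{unique}. This determines both $b$ and the metric of $M_S$.

\begin{step}\label{maximum}
Part~\textup{(\ref{main-gen})} holds.
\end{step}
The first assertion follows from Steps~\ref{minimal} and~\ref{homeo}. Now assume that the stretches are trivial, which means that $\kappa=1$ on every minimal set. The closure of any leaf in $Z$ contains a minimal set, so Step~\ref{closed} implies that $\kappa=1$ on all of $Z$.

Let $z\in F(M)$ be arbitrary. Every geodesic ray has an accumulation point in $M$. So Step~\ref{zoom} shows that the derivative of $\phi_z$ is a similarity wherever it exists and is invertible. By Theorem~\ref{classical}, we have $\phi_z\in G$. Hence $Z=M$, and $f^\flat$ is an isometry by Step~\ref{homeo}. It is unique by Corollary~\ref{unique}.
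\end{proof}

\section{Rigid and non-rigid laminations}

\begin{proof}[Proof of Corollary~\ref{teich}]
By Theorem~\ref{main}(\ref{main-min}), each point of $\Teich(M)$ is represented by exactly one stretch. So we may assume there is an end field $V$. It is unique by Lemma~\ref{one-end}.

The parallel endomorphisms of $V^\perp$ form an algebra $\mathcal A$ that contains the identity and is closed under transposition. If one of them vanishes at a point, then it vanishes on a dense leaf, and hence everywhere. Thus evaluation at a point embeds $\mathcal A$ in the algebra of $(n-1)\times(n-1)$ matrices. The stretches correspond to the matrices $\exp P$, where $P\in\mathcal A$ is symmetric and has trace $0$. These matrices $P$ form a Lie triple system, so their exponentials form a totally geodesic submanifold of $\SL_{n-1}(\real)/\SO(n-1)$.

The eigenvalues of an element of $\mathcal A$ are constant, by minimality. So a nonscalar symmetric element has a proper, nonzero eigenbundle, which is parallel. Conversely, the orthogonal projection onto such a subbundle is a nonscalar symmetric element of $\mathcal A$.
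\end{proof}

The next result explains the role of the measure in the earlier rigidity theorems. Recall that a finite measure on $M$ is \emph{harmonic} if it is invariant under heat diffusion along the leaves \cite{Garnett,Candel}. The local product of a transverse invariant measure with the leafwise volume is an example.

\begin{prop}\label{measure}
Let $f\colon M\to M'$ be a leafwise homotopy equivalence. The support of every harmonic measure $m$ lies in the set $Z$ on which $f$ can be made affine. If $m$ comes from a transverse invariant measure, then $f^\flat$ is an isometry on the support of $m$.
\end{prop}

\begin{proof}
Let $u$ be the distance to $Z$, for some metric on the compact space $M$. By Step~\ref{zoom}, the function $u\circ e_z$ tends to $0$ along almost every ray from $o$. So its average over the sphere of radius $R$ about $o$ tends to $0$ as $R\to\infty$. The heat kernel of $\hyp$ is radial, and its mass leaves every compact set as time increases. Hence the diffusions of $u$ tend to $0$ pointwise. By invariance and dominated convergence, $\int u\,dm=0$.

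Now let $m$ come from a transverse invariant measure, and let $U$ and $V$ be as in Step~\ref{poles}. The flow of $V$ lifts to $(x,y)\mapsto(x,e^ty)$. It therefore preserves $U$ and multiplies $m|_U$ by $e^{-(n-1)t}$. Since $m$ is finite, $m(U)=0$. Because $U$ is open in $Z$, it is disjoint from the support of $m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{restrict}]
Suppose $f_i\colon M\to M_i$ ($i=1,2$) have the same image in each $\Teich(K)$, and let $f_1'$ be a leafwise homotopy inverse of $f_1$. On each minimal set of $M_1$, the map $f_2f_1'$ is leafwise homotopic to an isometry. By Theorem~\ref{main}(\ref{main-gen}), the same is true on all of $M_1$. This proves injectivity.

A minimal set with a transverse invariant measure is rigid, by Proposition~\ref{measure}. Suppose a minimal set is not rigid. By Corollary~\ref{teich}, the fundamental group of each of its leaves acts on $\real^{n-1}$ by similarities whose linear parts preserve a proper, nonzero subspace. A discrete group of similarities is virtually abelian. For $n=3$, a rotation that preserves a line has angle $0$ or $\pi$. This excludes the other two conditions.
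\end{proof}

\begin{proof}[Proof of Theorem~\ref{bundles}]
(\ref{bundles-crit}) If $P$ is a $k$-dimensional subspace of $\real^{n-1}$, then the spheres $(x+P)\cup\{\infty\}$ have a common tangent plane at $\infty$, and this plane determines $P$. So $\Gr_k(T\sph)$ is $G$-equivariantly homeomorphic to the space of pairs consisting of an end field on $\hyp$ and a parallel field of $k$-planes. Such a pair on $M_Y$ is the same as a $\Gamma$-invariant pair on $\hyp\times Y$, and hence the same as a continuous, equivariant map $Y\to\Gr_k(T\sph)$. Since $M_Y$ is minimal, Corollary~\ref{teich} applies.

(\ref{bundles-eg}) Let $R\subset G$ be the group of maps $x\mapsto\lambda x+v$ with $\lambda>0$. It is transitive on $\hyp$, so $G/R$ is compact. Choose a continuous surjection $q$ from a Cantor set $C$ onto $G/R$, and let
$$\hat Y=\{\,c\in C^\Gamma\mid q(c_\gamma)=\gamma^{-1}q(c_e)\text{ for all }\gamma\in\Gamma\,\}.$$
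This set is nonempty, compact, and totally disconnected. It is invariant under the shift $(\delta c)_\gamma=c_{\delta^{-1}\gamma}$, and the map $c\mapsto q(c_e)$ is equivariant. Let $Y$ be a minimal subset of $\hat Y$. It maps equivariantly to $\sph$, where $\Gamma$ has no finite orbit. So $Y$ is infinite. Being minimal, it has no isolated points, and is therefore a Cantor set.

Put $M=M_Y$. The frame field $(y\,\partial/\partial x_1,\dots,y\,\partial/\partial x_{n-1},y\,\partial/\partial y)$ on $\hyp$ is $R$-invariant. Hence the map $Y\to G/R$ provides an end field $V$ on $M$, and a parallel orthonormal frame of $V^\perp$. In this frame, every constant matrix is parallel. So $\Teich(M)$ is the whole space $\mathcal P$ of positive-definite symmetric matrices of determinant $1$.

It remains to show that each isometry class is a null set in $\mathcal P$. Let $b\colon M_S\to M_{S'}$ be any isometry. By Lemma~\ref{one-end}, it preserves $V$. So, in half-space coordinates adapted to the frame, it lifts to
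$$(x,y)\longmapsto(\lambda Bx+v,\lambda y),\qquad\text{where }|\det B|=1\text{ and }S=B^{\mathsf T}S'B.$$
Here $B$ is the matrix of the derivative of $b$ on $V^\perp$. It is continuous, and constant on leaves, so it is constant on $M$.

Let $\pi\colon M\to N$ be the projection. Then $\pi b\colon M\to N$ is affine, and pulls back the metric of $N$ to the metric of $M_{B^{\mathsf T}B}$. By Corollary~\ref{unique}, the matrix $B^{\mathsf T}B$ depends only on the homotopy class of $\pi b$. There are only countably many homotopy classes of maps $M\to N$, because the space of maps is separable and nearby maps are homotopic. Thus $Q=B^{\mathsf T}B$ belongs to a countable set that does not depend on $S$, $S'$ or $b$. Finally,
$$\tr(Q^{-1}S)=\tr(B^{-1}S'B)=\tr S'.$$
So, for fixed $S'$, the possible matrices $S$ lie in countably many level sets of nonconstant analytic functions on the connected manifold $\mathcal P$.
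\end{proof}

\section{Other symmetric spaces}

Let $X=X_1\times\dots\times X_k$ be a symmetric space of noncompact type, with irreducible factors $X_i$. An \emph{$X$-lamination} is defined like a hyperbolic lamination, except that its leaves are locally isometric to $X$.

\begin{defn}
The boundary of a complex hyperbolic space is $H\cup\{\infty\}$, where $H$ is a Heisenberg group with dilations $\delta_y$, and the space itself is the group $H\rtimes\{\delta_y\}$ with a left-invariant metric. We extend Definition~\ref{affine-defn} to this case by taking $\alpha(x)=v\cdot A(x)$, where $v\in H$ and $A$ is an automorphism that commutes with the dilations. Norms and determinants of $A$ are computed on the horizontal subspace, whose dimension takes the place of $n-1$.

A map between symmetric spaces is \emph{affine} if, up to a permutation of the factors, it is a product of maps of the following kinds: homotheties and, on real or complex hyperbolic factors, homotheties composed with maps $\hat\phi$. It is \emph{homothetic} if only homotheties occur. These terms apply to a leafwise map when they apply to all of its lifts.
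\end{defn}

Hyperbolic-plane factors need an extra hypothesis, as they do in Mostow's theorem.

\begin{defn}
For an $X$-lamination $M$, let $M_*$ be the space of pairs $(x,E)$, where $x\in M$ and $E\subset T_xM$ is tangent to an irreducible factor. This is a finite cover of $M$. We say that $M$ has \emph{no detached plane factor} if the following holds whenever $\dim E=2$: the closure in $M_*$ of the integral manifold of $E^\perp$ through $(x,E)$ contains the entire leaf of $M_*$ through $(x,E)$.
\end{defn}

This condition is vacuous if no $X_i$ is a plane. It also holds for a closed manifold $\Gamma\backslash X$ if $k\ge2$ and $\Gamma$ is irreducible.

\begin{thm}[Mostow \cite{Mostow73}, Pansu \cite{Pansu}, Kleiner--Leeb \cite{KL}]\label{qi-symm}\mbox{}
\begin{enumerate}
\item\label{qi-symm-prod} A quasi-isometry $X\to X'$ between symmetric spaces of noncompact type is at bounded distance from a product of quasi-isometries between their factors, up to a permutation. Corresponding factors are homothetic. On a factor that is not a real or complex hyperbolic space, the quasi-isometry is at bounded distance from a homothety. All the constants depend only on $X$, $X'$, and the constants of the given quasi-isometry.
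\item\label{qi-symm-cplx} Theorem~\ref{classical} holds for complex hyperbolic spaces of complex dimension at least $2$, with Pansu's derivative in place of the usual one.
\end{enumerate}
\end{thm}

\begin{thm}\label{symm}
Let $f$ be a leafwise homotopy equivalence from an $X$-lamination $M$ to an $X'$-lamination $M'$. Assume that $M$ has no detached plane factor.
\begin{enumerate}
\item\label{symm-min} On each minimal set $K$, the map $f$ is leafwise homotopic to a unique affine map, which is a homeomorphism onto a minimal set of $M'$.
\item\label{symm-gen} If all of these affine maps are homothetic, then $f$ is leafwise homotopic to a unique homothetic homeomorphism.
\item\label{symm-meas} The affine map on $K$ is homothetic if $K$ has a nonzero transverse invariant measure, or if $X$ has no real or complex hyperbolic factor of real dimension greater than $2$.
\end{enumerate}
\end{thm}

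\begin{proof}
Let $F(M)$ now be the space of Riemannian coverings from $X$ onto leaves. It is compact, since it consists of the orthonormal frames in which the curvature tensor agrees with that of $X$ at a base frame. Lemmas~\ref{equicont} and~\ref{qi} hold with the same proofs.

By Theorem~\ref{qi-symm}(\ref{qi-symm-prod}), a lift of $f$ has a \emph{factor map} on each $X_i$. We obtain it by restricting the lift to the copy of $X_i$ through the base point, and projecting to the corresponding factor of $X'$. We identify that factor with $X_i$ by a homothety. If lifts converge, then, along a subsequence on which the permutation is constant, so do their factor maps. In rank one, it follows that the boundary maps converge uniformly. For a factor that is not real or complex hyperbolic, the nearby homotheties converge, because each is unique and is within a uniform distance of the factor map.

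We first show that every factor map on a hyperbolic plane has a M\"obius boundary map. Let $z\in F(M)$, let $X_1$ be a plane, and let $\phi$ be the boundary map on $X_1$ of a lift at $z$. Put
$$L=\{\,g\in\Isom(X_1)\mid\phi g\phi^{-1}\in\Isom(X_1)\,\}.$$
This is a closed subgroup. Let $p\in X_1$. By the hypothesis on $M$ and compactness of $F(M)$, there are isometries $g_j$ of $X_2\times\dots\times X_k$, such that $zg_j\to zg$. Here $g\in\Isom(X)$ preserves the first factor, and its component $g^{(1)}$ on that factor sends the base point to $p$. At each $zg_j$, the boundary map on $X_1$ is $\phi$, up to composition on the left with an isometry. Passing to the limit, we get $\phi g^{(1)}\in\Isom(X_1)\,\phi$, so $g^{(1)}\in L$.

Thus $L$ is transitive on $X_1$. So $L$ contains a conjugate of the group of maps $x\mapsto\lambda x+v$ with $\lambda>0$, and $\phi$ conjugates this subgroup to another one of the same kind. In suitable coordinates, $\phi$ fixes $\infty$ and normalizes the commutator subgroup, which is the group of translations. Hence $\phi$ is an affine map of $\real$, and so is M\"obius.

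Now let $Z_*\subset M_*$ be the set of pairs $(x,E)$ for which the factor map belonging to $E$ is at bounded distance from an affine map. Let $\kappa(x,E)$ be the distortion $\kappa$ of that map, taken to be $1$ for a homothety. By what has been shown, we have $(x,E)\in Z_*$ and $\kappa(x,E)=1$, except possibly when $E$ belongs to a real or complex hyperbolic factor of dimension greater than $2$.

The proof of Lemma~\ref{affine} applies to complex hyperbolic space without change, with $H$ as the group of translations. Hence Step~\ref{closed} holds for $Z_*$. Step~\ref{zoom} holds for rays that lie in one of the remaining factors, with $a_t$ acting on that factor alone. In the complex case, the convergence $\psi_t\to A$ is the definition of Pansu's derivative. Therefore, as in Step~\ref{minimal}, the set $Z_*$ contains every minimal set of $M_*$.

Let $K_*\subset M_*$ be the inverse image of a minimal set $K$. For a closed, saturated subset of $K_*$, the number of its points over $x\in K$ is upper semicontinuous in $x$ and constant along leaves. By minimality it is constant, so the subset is open in $K_*$. It follows that $K_*$ is a finite union of minimal sets, and hence that $K_*\subset Z_*$. So each lift of $f$ over $K$ is at bounded distance from a unique affine map, and these affine maps converge when the lifts do. Using them in place of $\hat\phi$ in Steps~\ref{straighten} and~\ref{homeo} and in Corollary~\ref{unique}, we obtain~(\ref{symm-min}).

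Every minimal set of $M_*$ projects onto a minimal set of $M$. So the hypothesis of (\ref{symm-gen}) says that $\kappa=1$ on all minimal sets of $M_*$. As in Step~\ref{maximum}, we get $\kappa=1$ on $Z_*$, and then every remaining factor map has a boundary map whose derivative is a similarity almost everywhere. By Theorems~\ref{classical} and~\ref{qi-symm}(\ref{qi-symm-cplx}), these boundary maps come from isometries. Thus $Z_*=M_*$, and Steps~\ref{straighten} and~\ref{homeo} give~(\ref{symm-gen}).

The second case of (\ref{symm-meas}) has already been proved. For the first, lift the transverse measure to $K_*$, and multiply it by the leafwise volume. The result is a finite measure of full support. On the open set $\{\kappa>1\}\subset K_*$, the poles define a continuous unit vector field tangent to $E$. Its flow contracts the leafwise volume at a definite exponential rate. As in Proposition~\ref{measure}, this open set has measure $0$, so it is empty.
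\end{proof}

\end{document}
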